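\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\varepsilon}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Maximally complex boundaries]{Maximally complex boundaries in projective space and in compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth, compact, oriented, maximally complex submanifold of $\CP^n$ of real dimension greater than $n$ bounds a holomorphic chain, and that this range of dimensions is sharp. More generally, such a submanifold of dimension $2m+1\ge3$ in a compact K\"ahler manifold $(X,\omega)$ bounds whenever $\omega^m$ is exact on it, for instance when its first Betti number vanishes. No assumption is made on the Levi form. We construct a complex strip along the submanifold and solve a Dirichlet problem on its maximal analytic continuation.
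\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n$ and $M\subset X$ an oriented real submanifold of dimension $2m+1$. The \emph{boundary problem} asks when $M$ bounds a complex subvariety or, more generally, a holomorphic chain. A necessary local condition is that $M$ be \emph{maximally complex}: each of its tangent spaces must contain a complex subspace of dimension $m$.

After Wermer's work on curves \cite{W}, Harvey and Lawson proved that for compact $M$ and $m\ge1$ this condition is sufficient in $\C^n$ \cite{HL1}. They then extended the result to the complement of a linear subspace of codimension $m$ in $\CP^n$ \cite{HL2}. The problem in the whole of $\CP^n$ was posed by King; see the survey \cite{Do}. There maximal complexity is in general not enough. Dolbeault and Henkin \cite{DH} characterized boundaries by the decomposability of an integral transform into shock waves. Dinh \cite{D} reduced the problem to that for a sufficiently large family of one-dimensional linear sections. Harvey and Lawson studied nonlinear moment conditions \cite{HL3} and projective linking numbers \cite{HL4}. Each of these criteria imposes infinitely many global conditions on $M$.

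The same difficulty arises for non compact submanifolds of $\C^n$. Della Sala and Saracco \cite{DS} solved the problem for submanifolds of suitably pseudoconvex boundaries under a condition of Lupacciolu type, denoted there by $(\star)$: the projective closure of $M$ has to miss an algebraic hypersurface.

Our purpose is to show that no subvariety needs to be avoided. If a compact submanifold $M\subset\CP^n$ misses an algebraic subvariety of codimension at most $m$, then the Fubini--Study form $\omega$ satisfies
\begin{enumerate}
\item[(T)] the restriction of $\omega^m$ to $M$ is exact.
\end{enumerate}
We prove that this topological condition is sufficient by itself, in any compact K\"ahler manifold. In $\CP^n$ it holds automatically when $\dim_\R M>n$.

As in \cite{DS}, the first step is a semi global result: after a small deformation along complex manifolds, $M$ becomes a real hypersurface of a complex submanifold $Y$ (Corollary~\ref{strip}). Since nothing is assumed on the Levi form, $M$ may contain compact sets laminated by complex $m$-manifolds, and there the local extension theorems for $CR$ functions do not apply. Condition (T) forces the normal bundle of such a lamination to have a positive direction. We use this to prove that the formal complex manifold determined by $M$ along the leaves converges and contains $M$.

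The second step is global. We continue $Y$ analytically as far as possible and obtain a K\"ahler manifold $Z$, in general incomplete, immersed in $X$. Oka's theorem provides enough pseudoconvexity for a Bochner inequality to hold on $Z$. From it we deduce that either $M$ bounds one of its two sides in $Z$, or $Z$ carries a closed holomorphic $1$-form $\beta$ with $\int_M\beta\wedge\omega^m\neq0$ (Theorem~\ref{global}). Condition (T) excludes the second possibility, and we arrive at our main results.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a compact K\"ahler manifold and $M\subset X$ a compact, oriented, maximally complex $C^\infty$ submanifold of dimension $2m+1\geq3$. If $M$ satisfies \emph{(T)}, in particular if $b_1(M)=0$, then $M$ bounds a holomorphic chain.
\end{theorem}

\begin{theorem}\label{proj}
Let $m\ge1$.
\begin{enumerate}
\item[(i)] If $2m+1>n$, every compact, oriented, maximally complex $C^\infty$ submanifold of $\CP^n$ of dimension $2m+1$ bounds a holomorphic chain.
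\item[(ii)] If $2m+1\le n$, there is a connected real analytic one which does not.
\end{enumerate}
\end{theorem}

For non compact submanifolds of $\C^n$ with smooth projective closure, this removes both pseudoconvexity and $(\star)$ from the existence problem when $2m+1>n$ (Corollary~\ref{noncompact}).

Several ingredients have predecessors. Deforming a hypersurface into a one-sided neighborhood is a technique of J\"oricke, Merker and Porten, used in projective space by Sarkis \cite{S}. Lemma~\ref{negative} is a version for laminations of a theorem of Deroin and Kleptsyn \cite{DK}, and its proof follows the idea of Ledrappier's inequality between entropy and exponents \cite{L}. Adachi \cite{A} and Brinkschulte \cite{B} used positivity to extend $C^\infty$ $CR$ sections from Levi flat hypersurfaces of a given complex manifold. Producing pluriharmonic functions from the ends of a complete K\"ahler manifold is a method of Gromov, Li, and Napier and Ramachandran; see \cite{G,NR}.

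We do not treat curves, nor the $C^1$ boundaries with singularities allowed in \cite{HL1,HL2}. The analysis of the laminated part of $M$ uses derivatives of every order.

\section{Definitions and Notations}\label{defs}

Unless otherwise stated, $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$, and $M\subset X$ is a compact, oriented, embedded $C^\infty$ submanifold without boundary, of dimension $2m+1\ge3$. We assume that it is maximally complex, that is, $H=TM\cap JTM$ has complex rank $m$. Then $TM+JTM$ has complex rank $m+1$. In suitable local coordinates $M$ is the graph of a smooth $CR$ map $f$ over a real hypersurface of $\C^{m+1}$.

A \emph{holomorphic $p$-chain} is a locally finite integer combination of irreducible $p$-dimensional analytic sets. We say that $M$ \emph{bounds} if there is a holomorphic $(m+1)$-chain $T$ of $X\setminus M$, of finite mass, whose boundary as a current of $X$ is $bT=[M]$. Rectifiable currents always have integer multiplicities.

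We use the following classical results. In (B), (C) and (D), $f$ is a smooth $CR$ map on a smooth real hypersurface $M_0\subset\C^{m+1}$.

\begin{enumerate}
\item[(A)] A closed, locally rectifiable current of bidimension $(p,p)$ is a holomorphic chain \cite{HS,Al}. Hence $M$ bounds as soon as $[M]$ is the boundary of a rectifiable current of bidimension $(m+1,m+1)$.
\item[(B)] If $M_0$ contains no germ of a complex $m$-manifold through $x$, then near $x$ the map $f$ extends holomorphically to one side of $M_0$ \cite{T}. Such extensions are smooth up to $M_0$ \cite{BER}.
\item[(C)] Let $P\subset M_0$ be a connected complex submanifold. If $f$ extends holomorphically to a full neighborhood of one point of $P$, it does so at every point of $P$ \cite{HT}.
\item[(D)] Locally $f=f^+-f^-$, where $f^\pm$ are holomorphic on the two sides of $M_0$ and smooth up to $M_0$ \cite{AH}.
\item[(E)] The domain of existence of a holomorphic map, that is, a connected component of the sheaf of germs of holomorphic maps $\C^p\to\C^k$, is Stein (Cartan--Thullen and Oka; see \cite[\S5.4]{H}).
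\end{enumerate}

We put $d^c=i(\bar\partial-\partial)$, and $\alpha^c=i(\alpha^{0,1}-\alpha^{1,0})$ for a real $1$-form $\alpha$. On a K\"ahler manifold, if $\alpha$ is closed then $d\alpha^c$ is a real $(1,1)$-form with trace $\dv\alpha$. In particular $\tr dd^c=\Delta$. In dimension $m+1$, for real $1$-forms $\eta,\alpha$ and a real $(1,1)$-form $\sigma$,
\begin{equation}\label{linear}
\begin{gathered}
\eta\wedge\alpha^c\wedge\omega^m=m!\,\langle\eta,\alpha\rangle\,dV,\\
\sigma^2\wedge\omega^{m-1}=(m-1)!\,\big((\tr\sigma)^2-|\sigma|^2\big)\,dV.
\end{gathered}
\end{equation}
On $\C^k$ we use the maximum norm.

\section{The Local and Semi Global Results}

We call $M$ \emph{extendable} at $x$ if, near $x$, it is the boundary of a smooth submanifold with boundary whose interior is complex. Equivalently, the graphing map $f$ extends holomorphically to one side. The local result is the following.

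\begin{proposition}\label{local}
If $M$ supports no nonzero closed positive current of bidimension $(m,m)$, then $M$ is extendable at every point.
\end{proposition}

The proof requires four lemmas. Let $S$ be the compact set of points where $M$ is not extendable.

\begin{lemma}
$S$ is laminated by complex $m$-manifolds tangent to $H$.
\end{lemma}

\begin{proof}
By (B), each $x\in S$ lies on a small connected complex $m$-manifold $P\subset M$. Write $f=f^+-f^-$ near $x$ as in (D). The map $f$ extends to the side $\pm$ near a point exactly when the boundary value of $f^\mp$ extends to a full neighborhood of that point. So $P\subset S$ by (C).

Take coordinates in which $z:M\to\C^m$ is a submersion with horizontal distribution $H$. A horizontal path that meets one of the manifolds $P$ stays in it for a short time. Since $S$ is closed, horizontal paths starting in $S$ therefore stay in $S$. By the monodromy theorem, the germs $P$ continue to disjoint holomorphic graphs over a fixed polydisc. These are the plaques. They depend smoothly on their initial points, because they are obtained by lifting radial segments.
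\end{proof}

Until the end of the proof of Proposition~\ref{local} we assume its hypothesis and suppose that $S\neq\emptyset$. Let $K\subset S$ be a minimal nonempty compact union of leaves. Then \emph{no plaque of $K$ is isolated}. Otherwise its leaf would be open in $K$, hence equal to $K$ and compact, and it would define a closed positive current.

\subsection{The normal bundle of the leaves}
Choose a vector field $\xi$ on $M$ transverse to $H$, with flow $\Phi_\sigma$. For each $x\in K$ choose holomorphic coordinates
$$(z,t,u)\in\C^m\times\C\times\C^{n-m-1}$$
centered at $x$, in which the plaque through $x$ is $P=\{t=u=0\}$ and $M$ is a graph $u=f(z,t)$ over a real hypersurface. By compactness these charts can be taken of uniform size, with uniform bounds on the derivatives of each order of the charts, of their inverses and of $f$. All the estimates below are uniform in $x$.

The forms $dz_i,d\bar z_i,dt$ are a coframe of $M$. If $g$ is $CR$, then $dg=\sum g_{z_i}dz_i+g_t\,dt$, and differentiating this identity shows that $g_t$ is again $CR$. So the maps $a_j=\frac1{j!}\partial_t^jf|_P$ are holomorphic. Taylor's formula along the arcs $z=\mathrm{const}$ gives, for every $N$,
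\begin{equation}\label{taylor}
f=\sum_{j=1}^Na_j(z)t^j+O(|t|^{N+1}).
\end{equation}
Replacing $u$ by $u-a_1(z)t$, we assume $a_1=0$. On $P$ we set
$$\varphi=-\log|dt(\xi)|,$$
and we scale $t$ so that $\varphi(0)=0$.

For a plaque $P'\neq P$ close to $P$, define $\delta=\delta_{P'}$ on $P$ by $\Phi_{\delta(y)}(y)\in P'$. In the flow coordinates $(y,\sigma)$ we have $H=\ker(d\sigma-\sigma\vartheta_\sigma)$, where $\vartheta_\sigma$ is a smooth family of $1$-forms on $P$. The form $\vartheta=\vartheta_0$ is defined globally along the leaves and depends only on $\xi$. Since $P'$ is tangent to $H$,
\begin{equation}\label{holonomy}
d\log|\delta|=\vartheta+O(\delta)\quad\text{in } C^1.
\end{equation}
In particular $|\delta|$ is comparable to $|\delta(x)|$ on $P$. On $P'$ we have $t=t_1(z)$, with $t_1$ holomorphic. Thus $t_1$ and its derivatives are $O(\delta)$, and expanding the flow gives
\begin{equation}\label{width}
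|t_1|=|\delta|\,e^{-\varphi}\,(1+O(\delta)),\qquad d\log t_1=O(1).
\end{equation}
Let $P'$ tend to $P$ in \eqref{holonomy} and \eqref{width}. We find that $\vartheta=d\psi$, where $\psi(0)=0$ and $\psi-\varphi$ is pluriharmonic. With $\Delta$ the Laplacian of the leaves, the function
$$\kappa=\dv\vartheta=\Delta\psi=\Delta\varphi$$
is therefore well defined and continuous on $K$. Replacing $\xi$ by $e^{-v}\xi$ changes it into $\kappa+\Delta v$.

\begin{lemma}\label{negative}
The field $\xi$ can be chosen so that $\kappa<0$ on $K$.
\end{lemma}

\begin{proof}
Let $\lambda=\inf_v\max_K(\kappa+\Delta v)$, where $v\in C^\infty(M)$, and suppose that $\lambda\ge0$. By the Hahn--Banach theorem there is a probability measure $\mu$ on $K$ with $\int\Delta v\,d\mu=0$ for all $v$ and $\int\kappa\,d\mu=\lambda$. By Garnett's description of such measures \cite{Ga}, in a flow box $\mu$ is the integral, with respect to a transverse measure $\nu$, of measures $h_{P'}\,dV$ on the plaques $P'$, with $h_{P'}$ positive and harmonic. We normalize $h_{P'}$ to be $1$ at the center of the plaque. By Harnack's inequality, $\log h_{P'}$ and its derivatives are then uniformly bounded in a smaller box. The support of $\mu$ is $K$, by minimality.

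We shall prove that the densities $h$ are constant on the plaques. Then $\mu$ defines a closed positive current, contrary to the hypothesis.

Fix $\e>0$ and choose $\xi$ with $\kappa\le\lambda+\e$. The negative part of $\kappa$ satisfies $\kappa^-\le\lambda+\e-\kappa$, so $\int\kappa^-d\mu\le\e$. The constants below may depend on $\xi$. Let $k\geq0$ be a smooth even function, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $x\in K$ and $s\le s_0\ll0$ put
$$G(x,s)=\int k\big(e^{-s}\delta_{P'}(x)\big)\,h_{P'}(\pi_{P'}x)\,d\nu(P'),\qquad G^*(x,s)=G(x,s+1).$$
Here $\pi_{P'}x=\Phi_{\delta_{P'}(x)}(x)$, and $\delta_{P'}=0$ for the plaque through $x$. The function $G$ is independent of the flow box, continuous, positive, and smooth in $s$ and along the leaves.

Divide a transversal into intervals whose length is a small multiple of $e^s$, and let $\nu_i$ be their masses. Over the $i$-th interval, $G\ge\nu_i/C$ and $G^*\le C\sum_{|j-i|\le C}\nu_j$. Hence
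\begin{equation}\label{cover}
\int\frac{G^*}{G}\,d\mu\le C,\qquad\int\frac{e^s}{G}\,d\mu\le C.
\end{equation}

Differentiation along the graphs $s=\psi+\mathrm{const}$ gives the operators
$$\widetilde\nabla=\nabla+\vartheta\,\partial_s,\qquad
\widetilde\Delta=\Delta+2\vartheta\cdot\nabla\partial_s+|\vartheta|^2\partial_s^2+\kappa\,\partial_s.$$
By \eqref{holonomy}, the first two derivatives of $k(e^{-s}\delta_{P'})$ along these graphs are $O(e^s)$. For the plaques that contribute to $G$, the map $\pi_{P'}$ changes the metric by $O(e^s)$ in $C^1$. Since $h_{P'}$ is harmonic, it follows that
\begin{equation}\label{almost}
\widetilde\Delta G=O(e^s)G^*,\qquad
\widetilde\nabla G=\int k(e^{-s}\delta_{P'})\,\nabla(h_{P'}\circ\pi_{P'})\,d\nu+O(e^s)G^*.
\end{equation}
In the last integral and in $G$, we may evaluate $h_{P'}$ and its derivatives at the point of $P'$ with the same coordinate $z$ as $x$, at the cost of an error $O(e^s)G$. The weight $k$ is a superposition of indicator functions of intervals containing the plaque of $x$. Lebesgue's differentiation theorem for $\nu$, applied for each fixed $z$, and \eqref{cover} then show that
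\begin{equation}\label{lebesgue}
\widetilde\nabla G/G\longrightarrow\nabla\log h\quad\text{in $\mu$-measure as }s\to-\infty.
\end{equation}

Now set
$$I(s)=\int\big(2\vartheta\cdot\nabla+|\vartheta|^2\partial_s+\kappa\big)\log G\;d\mu.$$
Green's formula on the plaques gives $\int\Delta\log G\,d\mu=0$. So, by \eqref{cover} and \eqref{almost},
$$I'(s)=\int\widetilde\Delta\log G\,d\mu=-\int|\widetilde\nabla G/G|^2\,d\mu+O(e^s).$$
On the other hand $|\nabla G|+|\partial_sG|\le CG^*$, $G\le C$ and $\log(1/G)\le|s|+e^s/G$. Thus \eqref{cover} gives $I(s)\le C+\e|s|$, and therefore
$$\int_{-R}^{s_0}\int|\widetilde\nabla G/G|^2\,d\mu\,ds\le C+\e R.$$
Divide by $R$ and let $R\to\infty$. By \eqref{lebesgue} and Fatou's lemma, $\int|\nabla\log h|^2d\mu\le\e$. Since $\mu$ does not depend on $\e$, we conclude that $\nabla h=0$.
\end{proof}

From now on $\kappa<0$. At $0$ the complex Hessian of $\varphi$, which is also that of $\psi$, has a uniformly negative eigenvalue. So for every sufficiently small $\rho_0$ there are $c>0$ and $0<\rho<\rho_0$ with the following property. For each $x\in K$ there is a circle $\Gamma\subset\{|z|\le\rho_0\}$, centered at $0$ in a complex line, such that
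\begin{equation}\label{mean}
\text{the means of $\varphi$ and $\psi$ on $a+\Gamma$ are at most $-c$ whenever $|a|\le\rho$.}
\end{equation}

\subsection{Convergence of the formal extension}

\begin{lemma}\label{converge}
The series $\sum a_j(z)t^j$ converges and is bounded on a neighborhood of $0$, uniformly in $x\in K$.
\end{lemma}

\begin{proof}
Let $A_j<\infty$ be the supremum of $|a_j(z)|$ over $x\in K$ and $|z|\le\rho$, and put $B_N(r)=\sum_{j=2}^NA_jr^{j-1}$. We claim that there are $\e,r_1>0$, independent of $N$, such that
\begin{equation}\label{boot}
r\le r_1\ \text{ and }\ B_N(r)\le\e\quad\Longrightarrow\quad B_N(r)\le\e/2.
\end{equation}
Since $B_N(0)=0$, continuity then gives $B_N(r_1)\le\e$ for all $N$, which proves the lemma.

Assume $B_N(r)\le\e$. Fix $x$ and a point $x'=(z_1,0,0)$ of its plaque with $|z_1|\le2\rho_0$. Primes refer to the chart at $x'$. The change of coordinates has the form
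\begin{equation}\label{change}
\begin{gathered}
z=Z(z')+O(|t'|+|u'|),\qquad u=O(|t'|+|u'|),\\
t=b(z')\,t'+O(|t'|^2+|u'|),
\end{gathered}
\end{equation}
where $Z$ is biholomorphic, $Z(0)=z_1$ and $|b(0)|=e^{-\varphi(z_1)}$. Consider the complex manifold
$$V=\Big\{u'=\sum_{j=2}^Na_j'(z')\,t'^j,\ |z'|<\rho,\ |t'|<r\Big\},$$
on which $|u'|\le\e r$. For small $r$, the equation $z=z_1$ determines on $V$ a holomorphic function $z'=O(r)$ of $t'$. Along this curve
$$t=b(0)t'+O\big((\e+r)r\big).$$
If $\e$ and $r$ are small, Rouch\'e's theorem on $|t'|=e^{-c/4}r$ shows that the curve contains a holomorphic graph $u=g(t)$ through $x'$, over the disc $|t|<e^{-c/2}|b(0)|r$. Moreover $|g|\le Cr$.

By \eqref{taylor} in the chart at $x'$, the distance from a point of $M$ near $x'$ to $V$ is $O(|t|^{N+1})$. Comparing with \eqref{taylor} in the chart at $x$, we see that the Taylor coefficients of $g$ up to order $N$ are the $a_j(z_1)$. Cauchy's inequalities give
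$$\log|a_j(z_1)|\le\log(Cr^{1-j})+j\big(c/2+\varphi(z_1)\big),\qquad j\le N.$$
Average over $z_1\in a+\Gamma$, with $|a|\le\rho$. Since $\log|a_j|$ is plurisubharmonic, \eqref{mean} yields
$$A_jr^{j-1}\le Ce^{-jc/2},\qquad j\le N,$$
with $C$ independent of $N$ and $r$. Choose $J$ with $C\sum_{j>J}e^{-jc/2}\le\e/4$, and then $r_1$ small enough for the above and with $B_J(r_1)\le\e/4$. This proves \eqref{boot}.
\end{proof}

The manifold $Y_x=\{u=\sum a_j(z)t^j\}$ is characterized by having contact of infinite order with $M$ along $P$. So it agrees with $Y_{x'}$ near each nearby point $x'\in P$. We replace $u$ by $u-\sum a_jt^j$, shrink the charts, and choose $\rho_0,\rho,c$ again. Now $Y_x=\{u=0\}$, and $u=O(|u'|)$ in \eqref{change}. On $M$, the map $u$ and its first derivatives are $O(|t|^N)$ for every $N$.

\subsection{The extension contains $M$}
Let $q=(x,P')$, where $x\in K$ and $P'\ne P$ is a plaque close to the plaque $P$ of $x$. Put $\ell=\ell(q)=|\delta_{P'}(x)|$, and let $\Sigma$ be the part of $M$ between $P$ and $P'$.

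\begin{lemma}\label{contains}
If $\ell$ is small enough, then $u=0$ on $\Sigma\cap\{|z|\le\rho\}$.
\end{lemma}

\begin{proof}
We show that all the moments of $u$ on the arcs joining $P$ to $P'$ vanish.

\emph{Step 1: the moments.} We use the rescaled coordinates $z$, $\tau=t/t_1(z)$ and $w=u/\ell^2$. One can parametrize $M$ by $z$ and a real variable $\sigma$, with $t=\sigma e(z,\sigma)$ and $e$ smooth and nowhere zero. If $P'$ is $\{\sigma=\sigma_1(z)\}$, put $\sigma=s\sigma_1(z)$. Then $\Sigma$ is parametrized by $z$ and $s\in[0,1]$, and for every $N$
\begin{equation}\label{thin}
\tau=s+O(\ell),\qquad w=O(\ell^N)\qquad\text{in }C^1.
\end{equation}

Let $\zeta$ be a holomorphic map to $\C^m$ which fibers $\Sigma$ by arcs joining $P$ to $P'$, and let $\Psi$ be a holomorphic $(m+1)$-form. By maximal complexity, $d\Psi$ and $\Psi\wedge d\zeta_i$ vanish on $\Sigma$. Also $\Psi$ vanishes on $P$ and $P'$. So the fiber integral of $\Psi$ is a closed $(m,0)$-form. We write it as
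$$R_\zeta\Psi(a)\,da_1\wedge\dots\wedge da_m,$$
and $R_\zeta\Psi$ is holomorphic.

Let $\Omega$ run over the products of $m+1$ of the differentials $dz_i,d\tau,dw_i$. For $j\ge0$, a multi-index $\beta\neq0$ and $|a|\le\rho$, consider the numbers
$$Q=4^{-j}\,\big|R_z(\tau^jw^\beta\Omega)(a)\big|,$$
and let $\NN(q)$ be their supremum. By \eqref{thin}, for each $N$ and all sufficiently small $\ell$,
\begin{equation}\label{apriori}
Q\le2^{-j}\ell^{N|\beta|},\qquad\text{hence}\qquad\NN(q)\le\ell^N.
\end{equation}

\emph{Step 2: change of chart.} Let $x'=(z_1,0,0)$, with $|z_1|\le2\rho_0$, and $q'=(x',P')$. We claim that
\begin{equation}\label{transfer}
\big|R_z(\tau^jw^\beta\Omega)(z_1)\big|\le C^{|\beta|}(4+C\ell)^j\,\NN(q').
\end{equation}
On the polydisc $\{|z'|<3\rho,\ |\tau'|<12,\ |w'|<3\}$, formulas \eqref{width} and \eqref{change} give
\begin{equation}\label{rescaled}
z=Z(z'+g),\qquad g=O(\ell),\qquad\tau=\tau'+O(\ell),\qquad w=O(|w'|),
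\end{equation}
with $g$ holomorphic. For the third relation, note that $t=b(z')t'+O(\ell^2)$ and likewise $t_1(z)=b(z')t_1'(z')+O(\ell^2)$.

Put $\zeta_\lambda=z'+\lambda g$ for $\lambda\in\C$, $|\lambda|<2$. By \eqref{thin} and \eqref{rescaled}, these maps fiber $\Sigma$ by arcs over $|a|<\rho/2$. The function $R_{\zeta_\lambda}\Psi(a)$ is holomorphic in $(a,\lambda)$, by the argument of Step 1 applied to the form $\Psi\wedge d\lambda$ and the map $(\zeta_\lambda,\lambda)$. For a test function $\chi$ we have, up to a fixed sign,
$$\int\chi(a)\,R_{\zeta_\lambda}\Psi(a)\,da\wedge d\bar a=\int_\Sigma\chi(\zeta_\lambda)\,\Psi\wedge d\bar\zeta_{\lambda,1}\wedge\dots\wedge d\bar\zeta_{\lambda,m}.$$
Apply powers of $\partial/\partial\lambda$, which annihilates $\bar\zeta_\lambda$, at $\lambda=0$, and integrate by parts. This computes the Taylor series in $\lambda$. At $\lambda=1$ we obtain
\begin{equation}\label{lagrange}
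R_{\zeta_1}\Psi=\sum_{\gamma\in\mathbb N^m}\frac{(-1)^{|\gamma|}}{\gamma!}\,\partial^\gamma R_{z'}(g^\gamma\Psi).
\end{equation}

For a power series $F=\sum F_{\gamma j\beta}\,z'^\gamma\tau'^jw'^\beta$, let $\|F\|=\sum|F_{\gamma j\beta}|\,\rho^{|\gamma|}4^j$. This norm is submultiplicative. If $F$ vanishes on $\{w'=0\}$, termwise integration gives
$$|R_{z'}(F\Omega')|\le\|F\|\,\NN(q')\quad\text{on }|z'|\le\rho.$$
By \eqref{rescaled} and Cauchy's inequalities, $\|\tau\|\le4+C\ell$, $\|w_i\|\le C$ and $\|g_i\|\le C\ell$. The coefficients of $\Omega$ in the basis of the forms $\Omega'$ also have bounded norm. So, for $\Psi=\tau^jw^\beta\Omega$, the term of index $\gamma$ in \eqref{lagrange} is bounded at $0$ by
$$(C\ell/\rho)^{|\gamma|}\,C^{|\beta|}(4+C\ell)^j\,\NN(q').$$
Finally $R_z\Psi(z_1)$ and $R_{\zeta_1}\Psi(0)$ differ by the Jacobian factor of $Z$. Summing over $\gamma$ proves \eqref{transfer}.

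\emph{Step 3: the maximum principle.} We fix $N$ large and then $\ell_0<1/e$ small, as specified below. Let $A$ be the supremum of the exponents for which
\begin{equation}\label{exponent}
\NN(q)\le(\ell/\ell_0)^A\quad\text{for all $q$ with }\ell<\ell_0.
\end{equation}
By \eqref{apriori}, $A\ge N$. Suppose that $A<\infty$. Then \eqref{exponent} holds for $A$ itself. It also holds for $\ell_0\le\ell\le C\ell_0$, since there $\NN\le1$.

Take $q$ with $\ell<\ell_0$ and put $\Lambda=\log(\ell_0/\ell)$. By \eqref{holonomy} and \eqref{mean}, the mean of $\log\ell(q')$ over $z_1\in a+\Gamma$ is at most $\log\ell-c/2$. Averaging the logarithm of \eqref{transfer} therefore gives
\begin{equation}\label{average}
\log Q\le C_1\big(|\beta|+\ell j\big)-A\Lambda-Ac/2,
\end{equation}
with $C_1$ independent of $N$ and $\ell_0$. We require that $N\geq 4/c$, that $C_1/N\le c/8$, and that $2C_1\ell\log(1/\ell)\le c/8$ for $\ell<\ell_0$.

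We claim that $\log Q\le-A\Lambda-1$. If not, then $\log Q>-A\log(1/\ell)$, and \eqref{apriori} forces $|\beta|\le A/N$ and $j\le2A\log(1/\ell)$. But then \eqref{average} gives $\log Q\le-A\Lambda-Ac/4\le-A\Lambda-1$, a contradiction.

Thus $\NN(q)\le e^{-1}(\ell/\ell_0)^A$ for all $\ell<\ell_0$. By \eqref{apriori} with a larger $N$, we also have $\NN(q)\le(\ell/\ell_0)^{A+1}$ for $\ell$ below some $\ell_1>0$. Together these estimates give \eqref{exponent} with an exponent greater than $A$, which is absurd.

So $A=\infty$, and $\NN(q)=0$ for $\ell<\ell_0$. In particular $\int w_i\,\tau^j\,d\tau=0$ for all $i$ and $j$ on each arc $\Sigma\cap\{z=a\}$, $|a|\le\rho$. By \eqref{thin}, $\tau$ embeds this arc in $\C$. Polynomials are dense among the continuous functions on an arc, so $w=0$ there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
Since $P$ is not isolated, we can apply Lemma~\ref{contains} to a plaque $P'$ such that a third plaque of $K$ lies strictly between $P$ and $P'$. Near the point $z=0$ of the third plaque, $M$ is a real hypersurface of the complex manifold $Y_x$. So $M$ is extendable at a point of $K\subset S$, a contradiction. Hence $S=\emptyset$.
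\end{proof}

\begin{corollary}[Semi global result]\label{strip}
Under the hypothesis of Proposition~\ref{local}, every neighborhood of $M$ contains a locally closed complex submanifold $Y$ of dimension $m+1$ and a compact real hypersurface $M'\subset Y$, isotopic to $M$, such that $[M']-[M]$ is the boundary of a rectifiable current of bidimension $(m+1,m+1)$.
\end{corollary}

\begin{proof}
Choose a smooth submanifold $\Pi\cong M\times(-1,1)$ containing $M=M\times\{0\}$ and tangent along it to $TM+JTM$. Let $r$ be a tubular retraction onto $\Pi$. Near $M$, each local extension is the image of a section of $r$ over one of the two sides of $M$ in $\Pi$. Let $M^\pm\subset M$ be the open set of points at which there is such a section on the side $\pm$. By Proposition~\ref{local}, $M=M^+\cup M^-$.

Two sections on the same side agree near their common boundary points, because a holomorphic map is determined by its boundary values. So they glue to sections over neighborhoods $U^\pm$ of $M^\pm$ in the two closed halves of $\Pi$. Over the interior of $U^+\cup U^-$ we obtain a $C^1$ section whose image $Y$ has complex tangent spaces. Thus $Y$ is a complex submanifold.

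Take $h\in C^\infty(M)$, positive outside $M^-$ and negative outside $M^+$. The compact sets $\{h\ge0\}$ and $\{h\le0\}$ lie in $M^+$ and $M^-$ respectively. For small $\e>0$, the graph of $\e h$ therefore lifts to a hypersurface $M'\subset Y$. The region between $M$ and this graph, counted with the sign of $h$, lifts to the required current.
\end{proof}

\section{The Global Result}

We now assume that a complex strip is given. The only obstruction that remains is an analogue of the moments condition for curves.

\begin{theorem}\label{global}
Let $Y\subset X$ be a locally closed complex submanifold of dimension $m+1\ge2$, and $M\subset Y$ a compact, connected, oriented real hypersurface. If $M$ does not bound, there is a closed holomorphic $1$-form $\beta$ on a neighborhood of $M$ in $Y$ such that
$$\int_M\beta\wedge\omega^m\neq0.$$
\end{theorem}

We first construct the manifold on which the proof takes place, and establish two lemmas about it.

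\subsection{The maximal continuation}
Shrink $Y$ to a collar $M\times(-1,1)$. Consider the set of all germs of $(m+1)$-dimensional complex submanifolds of $X$. Give it the topology in which the germs of any one submanifold form an open set. It is Hausdorff by the identity principle. Let $Z$ be the connected component containing $Y$. It is a complex manifold, and the map $\iota:Z\to X$ that sends a germ to its base point is a holomorphic immersion.

We pull back functions and forms from $X$ without changing notation. Thus $(Z,\omega)$ is a connected K\"ahler manifold, in particular second countable. We denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the $L^2$ norm and product, and by $H^1_0$ the closure of $C_c^\infty$ in the Sobolev space $H^1$. Functions are real valued.

\begin{lemma}\label{stein}
Let $B\subset X$ be a coordinate ball and $U$ a connected component of $\iota^{-1}(B)$. There is a proper analytic subset $A\subset U$ such that $U\setminus A$ is Stein.
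\end{lemma}

\begin{proof}
Choose linear coordinates $B\subset\C^{m+1}\times\C^{n-m-1}$ such that the Jacobian of the projection $U\to\C^{m+1}$ is not identically zero, and let $A$ be its zero set. The points of the connected manifold $U\setminus A$ are graphs of germs of holomorphic maps $\C^{m+1}\to\C^{n-m-1}$. These germs belong to a single domain of existence $D$, which is Stein by (E). Let $F:D\to\C^n$ be the graph map. By the maximality of $Z$, the set $U\setminus A$ is a whole connected component of $F^{-1}(B)$. Hence it is Stein.
\end{proof}

\begin{lemma}\label{bochner}
Let $f\in H_0^1(Z)$ be smooth, with $\Delta f\in L^2$, and let $\eta$ be a smooth closed real $1$-form with compact support. Then $\alpha=\eta-df$ satisfies
$$\|d\alpha^c\|\le\|\dv\alpha\|.$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $D=\{r<0\}\Subset Z$ be a smooth pseudoconvex domain, and let $f\in C^\infty(\overline D)$ vanish on $bD$. Write $f=gr$. By Stokes' theorem,
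$$\int_D(dd^cf)^2\wedge\omega^{m-1}=\int_{bD}g^2\,d^cr\wedge dd^cr\wedge\omega^{m-1}\ge0.$$
By \eqref{linear}, this means that $\|dd^cf\|\le\|\Delta f\|$ on $D$.

\emph{Step 2.} Let $U$ and $A$ be as in Lemma~\ref{stein}, and let $f\in H^1_0(U)$ be smooth, with $\Delta f\in L^2$. Exhaust $U\setminus A$ by smooth, relatively compact, pseudoconvex domains $D_j$. Let $f_j$ be the orthogonal projection of $f$ on $H_0^1(D_j)$. Then $f_j-\Delta f_j=f-\Delta f$ in $D_j$, and $f_j$ is smooth on $\overline D_j$.

A proper analytic subset has zero capacity, so $\bigcup_j H^1_0(D_j)$ is dense in $H^1_0(U)$. Hence $f_j\to f$ in $H^1$, and $\|\Delta f_j\|_{L^2(D_j)}\to\|\Delta f\|_{L^2(U)}$. Step 1 and weak lower semicontinuity give $\|dd^cf\|\le\|\Delta f\|$ on $U$.

\emph{Step 3.} Let $f$ be as in the statement. Choose finitely many smooth functions $\chi_i$ on $X$, compactly supported in coordinate balls $B_i$, with $\sum\chi_i^2=1$. The forms $d\chi_i$ and $dd^c\chi_i$ are bounded on $Z$. So Step 2 applies to $\chi_if$ on each component of $\iota^{-1}(B_i)$. Summing over the components, we get
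$$dd^c(\chi_if)\in L^2,\qquad\int_Z\big(dd^c(\chi_if)\big)^2\wedge\omega^{m-1}\ge0.$$
Since $f=\sum\chi_i(\chi_if)$, we also have $dd^cf\in L^2$. Using $\sum\chi_i\,d^c\chi_i=0$, one computes
$$\sum_id^c(\chi_if)\wedge dd^c(\chi_if)-d^cf\wedge dd^cf=f\,\Upsilon,$$
where
$$\Upsilon=d^cf\wedge\sum_i(\chi_i\,dd^c\chi_i+d^c\chi_i\wedge d\chi_i)+f\sum_id^c\chi_i\wedge dd^c\chi_i.$$
Both $\Upsilon$ and $d\Upsilon$ are in $L^2$. Hence $\int d(g\,\Upsilon\wedge\omega^{m-1})=0$ for $g\in C_c^\infty(Z)$, and by density for $g=f$. It follows that $\int(dd^cf)^2\wedge\omega^{m-1}\ge0$.

Finally, $(d\alpha^c)^2-(dd^cf)^2$ is the differential of a form with compact support. So $\int(d\alpha^c)^2\wedge\omega^{m-1}\ge0$, and \eqref{linear} concludes the proof.
\end{proof}

\subsection{The Dirichlet problem}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $s$ be the collar coordinate on $Y$. Let $\chi(s)$ be smooth and nondecreasing, equal to $0$ for $s\le-1/2$ and to $1$ for $s\ge1/2$. Extend $\eta=d\chi$ by zero to $Z$.

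It is enough to show that either $M$ bounds, or there is a real $1$-form $\alpha$ on $Z$ with
\begin{equation}\label{goal}
d\alpha=d\alpha^c=0,\qquad(\eta,\alpha)\neq0.
\end{equation}
Indeed, $\beta=\alpha+i\alpha^c$ is then a closed $(1,0)$-form, hence holomorphic. By \eqref{linear}, $\int_M\alpha^c\wedge\omega^m=\pm m!\,(\eta,\alpha)\ne0$.

For $\e>0$ let $f_\e$ minimize
$$\|\eta-df\|^2+\e\|f\|^2$$
on $H_0^1(Z)$. Let $E_\e>0$ be the minimum, and put $\alpha_\e=\eta-df_\e$. The Euler equation is
\begin{equation}\label{euler}
(\alpha_\e,dg)=\e(f_\e,g),\qquad g\in H^1_0(Z).
\end{equation}
Thus $f_\e$ is smooth and $\dv\alpha_\e=-\e f_\e$. Taking $g=f_\e$ and using Lemma~\ref{bochner}, we obtain
\begin{equation}\label{basic}
(\eta,\alpha_\e)=E_\e,\qquad\|d\alpha_\e^c\|\le\e\|f_\e\|,\qquad\e\|f_\e\|^2\le E_\e.
\end{equation}
As $\e$ decreases to $0$, $E_\e$ decreases to a limit $E\ge0$. We distinguish three cases.

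\emph{Case 1: $E>0$.} The forms $\alpha_\e$ are bounded in $L^2$, and $\|d\alpha^c_\e\|\le\sqrt{\e E_\e}\to0$. Any weak limit satisfies \eqref{goal}.

\smallskip
If $E=0$, then $\eta$ is an $L^2$ limit of exact forms, so its periods vanish. Hence $M$ separates $Z$ into two components $Z_0$ and $Z_1$. We extend $\chi$ to $Z$ by the constant $k$ on $Z_k\setminus Y$, so that $\eta=d\chi$ everywhere.

\emph{Case 2: $E=0$, and $\|f_\e\|$ is bounded along a sequence $\e\to0$.} A weak limit $f\in H^1_0(Z)$ satisfies $df=\eta$, so $f=\chi+c$ for some constant $c$. Choose $k\in\{0,1\}$ with $c+k\neq0$. Since $f\in L^2$, the volume of $Z_k$ is finite.

Take $g_j\in C_c^\infty(Z)$ converging to $f/(c+k)$ in $H^1$, and $\theta\in C^\infty_c(Z)$ equal to $1$ on $\{|s|\le1/2\}$. The functions $\theta_j=\theta+(1-\theta)g_j$ have compact support, equal $1$ on $M$, and tend to $1$ in $H^1(Z_k)$. For a smooth $(2m+1)$-form $\gamma$ on $X$, Stokes' theorem gives
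$$\pm\int_M\gamma=\int_{Z_k}\big(\theta_j\,d\gamma+d\theta_j\wedge\gamma\big)\longrightarrow\int_{Z_k}d\gamma.$$
So $\iota_*[Z_k]$ is a rectifiable current of bidimension $(m+1,m+1)$ with boundary $\pm[M]$. By (A), $M$ bounds.

\emph{Case 3: $E=0$ and $\|f_\e\|\to\infty$.} Put $\phi=\chi-f_\e$, so that $d\phi=\alpha_\e$. For $a<b$ let $T(y)=\min(b,\max(a,y))$. The function $T(\chi)-T(\phi)$ lies in $H_0^1(Z)$, and its product with $f_\e$ is nonnegative. So \eqref{euler} gives
$$\|dT(\phi)\|^2\le(\alpha_\e,dT(\chi)).$$
The function $T(\chi)-T(0)-(T(1)-T(0))\chi$ is supported in $\{|s|\le1/2\}$ and bounded by $b-a$. Use it in \eqref{euler}, and note that $\e\|f_\e\|\le E_\e/\|f_\e\|$ by \eqref{basic}. For small $\e$ and all $a<b$ we get
\begin{equation}\label{trunc}
\|dT(\phi)\|^2\le(b-a)\big(E_\e+C\e\|f_\e\|\big)\le2(b-a)E_\e.
\end{equation}

Let $c_\e$ be a median of $\phi$ on a fixed ball of $Z$, and put $v_\e=(\phi-c_\e)/E_\e$. By \eqref{trunc}, the truncation of $v_\e$ at the levels $\pm L$ has Dirichlet integral at most $4L$. It has median $0$ on the ball. Let $D\Subset Z$ be a smooth connected domain containing the ball. The Sobolev--Poincar\'e inequality on $D$, with exponent $2(m+1)/m$, gives
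$$\operatorname{vol}\big(D\cap\{|v_\e|>L\}\big)\le C_D\,L^{-(m+1)/m}.$$
Hence $v_\e$ is bounded in $L^1_{\mathrm{loc}}(Z)$, and a subsequence converges to a distribution $v$. By \eqref{basic}, $\|dd^cv_\e\|\le1/\|f_\e\|\to0$ and $(\eta,dv_\e)=1$. So $v$ is pluriharmonic and $\alpha=dv$ satisfies \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $b_1(M)=0$, then $H^{2m}(M,\R)=0$ by Poincar\'e duality, and (T) holds.

Assume (T). By (A) we may treat the components of $M$ separately, so let $M$ be connected. The form $\omega^m$ is exact on a tubular neighborhood $I$ of $M$. Hence any closed positive current of bidimension $(m,m)$ supported in $M$ has zero mass, and Corollary~\ref{strip} provides $M'\subset Y\subset I$. By Stokes' theorem, $\int_{M'}\beta\wedge\omega^m=0$ for every closed $1$-form $\beta$. So $M'$ bounds, by Theorem~\ref{global}. Subtracting the current of Corollary~\ref{strip} and applying (A), we conclude that $M$ bounds.
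\end{proof}

\begin{remark}
The K\"ahler hypothesis cannot be dropped. The image of the unit sphere in the Hopf manifold $(\C^{m+1}\setminus\{0\})/(z\sim2z)$ has $b_1=0$, but it is not even homologous to zero. On the other hand (T) is not a necessary condition, as $S^1\times\CP^m\subset\CP^1\times\CP^m$ shows.
\end{remark}

\section{Application to Projective Space}

In this section $X=\CP^n$, $\omega$ is the Fubini--Study form, and $h$ is the hyperplane class.

\begin{proof}[Proof of Theorem~\ref{proj}(i)]
Let $\xi$ be a vector field on $M$ transverse to $H$. Then $J\xi$ is nowhere tangent to $M$. A small displacement along $J\xi$ gives a submanifold $M_1$ isotopic to $M$ and disjoint from it. So $M\times M_1$ misses the diagonal of $\CP^n\times\CP^n$, and the class $\sum_ih^i\otimes h^{n-i}$ of the diagonal restricts to zero on $M\times M_1$. By the K\"unneth formula over $\R$,
$$h^m|_M\otimes h^{n-m}|_M=0.$$
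Hence one of the two factors vanishes. If $2m+1>n$, then $n-m\le m$, and in either case $h^m|_M=0$. This is condition (T), and Theorem~\ref{main} applies.
\end{proof}

Theorem~\ref{proj}(ii) is proved by the following example.

\begin{example}\label{sharp}
Let $A=\C\setminus\{0,2\}$ and $g(t)=\exp\big(\frac1t+\frac1{t-2}\big)$. Let $e_0,\dots,e_m$ be the standard basis of $\C^{m+1}$, with coordinates $x_0,\dots,x_m$. Define
$$F:A\times\CP^m\to\CP^{2m+1}\subset\CP^n,\qquad F(t,[x])=[x:B(t)x],$$
where $B(t)x=tx+g(t)x_0e_1$. Since $x\mapsto x_0e_1$ is nilpotent, the matrices $B'(t)$ and $B(t)-B(s)$, $t\neq s$, are invertible. So $F$ is an injective holomorphic immersion. Hence $M=F(S^1\times\CP^m)$ is a compact, connected, orientable, real analytic, maximally complex submanifold of dimension $2m+1$. It is a hypersurface of $Y=F(\{1/2<|t|<3/2\}\times\CP^m)$, and we orient it as the boundary of the inner half $Y_-$.

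Suppose that $M$ bounds a chain $T$. Then $T-[Y_-]$ is closed near $M$, so by (A) it is a holomorphic chain there. In particular it has the same multiplicity along the two halves of $Y$. Thus $T$ has nonzero multiplicity along one of them. By the identity principle, the support of $T$ contains $F(A'\times\CP^m)$, where $A'$ is one of the two components of $A\setminus S^1$.

Take $x$ with $x_0=1$, and $c\notin g(S^1)\cup\{0\}$. The affine line $t\mapsto[x:tx+ce_1]$ does not meet $M$. It meets the support of $T$ at the solutions of $g(t)=c$ in $A'$, and these accumulate at $0$ or at $2$. So the whole line lies in the support. As $x$ and $c$ vary, these lines fill a complex manifold of dimension $m+2$. This is impossible, so $M$ does not bound.
\end{example}

We end by returning to non compact boundaries.

\begin{corollary}\label{noncompact}
Let $M\subset\C^n$ be a closed, maximally complex submanifold of dimension $2m+1\ge3$, whose closure $\overline M$ in $\CP^n$ is a smooth oriented submanifold without boundary. Suppose that $2m+1>n$ or, more generally, that $\overline M$ satisfies \emph{(T)}. Then $M$ is the boundary in $\C^n$ of a holomorphic chain of finite Fubini--Study volume.
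\end{corollary}

\begin{proof}
By continuity $\overline M$ is maximally complex. It bounds by Theorem~\ref{proj} or Theorem~\ref{main}, and we restrict the chain to $\C^n$.
\end{proof}

\begin{example}
Some hypothesis at infinity is needed even when $2m+1>n$. With $g$ as in Example~\ref{sharp}, let
$$M=\{(t,g(t)):|t|=1\}\times\C^m\subset\C^{m+2}.$$
The argument of that example, applied to the lines $\C\times\{c\}\times\{x\}$, shows that $M$ is not the boundary of any holomorphic chain of locally finite mass.
\end{example}

\end{document}
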